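\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}

\begin{document}
\title[Cell-like maps in dimensions two and three]{Generalized manifolds, cell-like maps, and ANR's of dimension two and three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A cell-like image of a closed manifold is a generalized manifold exactly when it is finite-dimensional. Cell-like maps can raise the dimension of $2$-dimensional compacta, whereas they cannot raise the dimension of $3$-manifolds. We settle the two cases which lie between these classical results. Every cell-like image of a $2$-dimensional compact ANR is an ANR of dimension at most two. On the other hand, there is a contractible finite $3$-dimensional polyhedron which admits a cell-like map onto an infinite-dimensional compactum of nontrivial shape. In fact, every compactum of integral cohomological dimension at most two embeds in a cell-like image of this single polyhedron.
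\end{abstract}
\maketitle

\section{Introduction}\label{s1}

A \emph{compactum} is a compact metric space. We write $\dim$ for the covering dimension and $\dim_{\Z}$ for the integral cohomological dimension. A nonempty compactum is \emph{cell-like} if it has the shape of a point. For a subset of an absolute neighborhood retract (ANR), this means that it is null-homotopic in each of its neighborhoods. A map is \emph{cell-like} if all its point inverses are cell-like.

A \emph{generalized $n$-manifold} is a finite-dimensional locally compact ANR with the local homology of $\R^n$. Surgery on such spaces depends on finite dimensionality from its first step. For instance, the normal invariants studied by Hegenbarth and Repov\v{s}~\cite{HR} start from an embedding into a Euclidean space. The classical source of examples is a cell-like map $f:M^n\to X$ of a closed manifold. The space $X$ always has the local homology of $\R^n$, and it is an ANR if it is finite-dimensional (cf. Lacher~\cite{La}). One is thus led to the \emph{cell-like mapping problem}: on which spaces can a cell-like map raise dimension? We refer to Mitchell and Repov\v{s}~\cite{MR} for its history.

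The first dimension-raising cell-like map was obtained by Dranishnikov~\cite{Dr}. The following two results show that such maps exist already on $2$-dimensional compacta.

\begin{theorem}\label{known}
{\rm (a) (Edwards and Walsh~\cite{Wa})} Every compactum $Y$ with $\dim_{\Z}Y\le n$ is a cell-like image of a compactum of dimension at most $n$.

{\rm (b) (Dydak and Walsh~\cite{DW})} There is an infinite-dimensional compactum $Y$ with $\dim_{\Z}Y=2$.
\end{theorem}

A cell-like map $A\to Y$ of a closed subset of a compactum $P$ extends to the cell-like quotient map $P\to P\cup_A Y$. Hence dimension can be raised on every manifold of dimension at least five. It can also be raised on some $3$-dimensional absolute retract, since every $2$-dimensional compactum lies in one (Bothe~\cite{Bo}). Bothe's retracts are built by an infinite process and are in general far from being polyhedra.

In the other direction, Kozlowski and Walsh~\cite{KW} proved that cell-like maps do not raise the dimension of $3$-manifolds. Their proof uses aspherical neighborhoods, supplied by the Sphere Theorem. Daverman~\cite{Da} and Daverman and Dranishnikov~\cite{DD} extended this method to compacta satisfying hereditary asphericity conditions.

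To our knowledge, two basic cases have remained open. The first is that of \emph{$2$-dimensional ANR's}, where the asphericity method runs into Whitehead's question about subcomplexes of aspherical $2$-complexes. The second is that of \emph{$3$-dimensional polyhedra}, which were considered by Kozlowski, Row and Walsh under the additional assumption that the point inverses are at most $1$-dimensional. In this paper we answer both questions. The answers turn out to be different.

\begin{theorem}\label{A}
Let $P$ be a compact ANR with $\dim P\le 2$ and let $f:P\to Y$ be a cell-like map onto a compactum. Then $Y$ is an ANR and $\dim Y\le 2$.
\end{theorem}

For an integer $k\ge 2$, put $J=[-1,1]$ and
\[
C_k=\{x\in[0,1]^k : \text{at most two coordinates of $x$ are nonzero}\},\qquad P_k=C_k\times J .
\]
The space $C_k$ is the cone over the complete graph on $k$ vertices, so $P_k$ is a compact contractible $3$-dimensional polyhedron.

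\begin{theorem}\label{B}
There is an integer $k$ with the following properties.

{\rm (a)} Every compactum $Y$ with $\dim_{\Z}Y\le 2$ is a cell-like image of a compact subset of $P_k$.

{\rm (b)} There is a cell-like map of $P_k$ onto an infinite-dimensional compactum which admits an essential map to $S^3$.
\end{theorem}

Thus the least dimension in which a cell-like map can raise dimension is exactly three, both for compact ANR's and for compact polyhedra. For generalized manifolds this gives the following sharp criterion.

\begin{corollary}\label{C}
Let $f:M^n\to X$ be a cell-like map of a closed manifold onto a compactum. If all nondegenerate point inverses of $f$ lie in a compact ANR of dimension at most two, then $X$ is a generalized $n$-manifold. For every $M^n$ with $n\ge 5$, this becomes false if the ANR is replaced by a compact $3$-dimensional polyhedron.
\end{corollary}

A function $\rho$ with $\rho(r)\to 0$ as $r\to 0$ is a \emph{contractibility function} for a metric space if, for all $r$ in some interval $(0,R)$ on which $\rho$ is defined, each ball of radius $r$ is null-homotopic in the concentric ball of radius $\rho(r)$. In high dimensions, manifolds with a common contractibility function can converge to an infinite-dimensional space (cf. Moore~\cite{Mo} and Dranishnikov, Ferry and Weinberger~\cite{DFW}). The proof of Theorem~\ref{A} excludes this in dimension two, however singular the spaces may be.

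\begin{corollary}\label{D}
If compacta of dimension at most two have a common contractibility function and converge in the Gromov--Hausdorff metric to a compactum $Y$, then $\dim Y\le 2$.
\end{corollary}

The proofs are organized as follows. In Section~\ref{s2} we replace aspherical neighborhoods by neighborhoods which have an \emph{acyclic covering space}. In dimension two such coverings always exist, by an argument of Adams~\cite{Ad} and Strebel~\cite{St}. We show that they suffice for lifting nerves of arbitrary dimension, with control independent of that dimension.

In Section~\ref{s3} we construct a cell-like map from a compact subset of $P_k$ onto the universal $2$-dimensional Menger compactum. The complexes which approximate this compactum are embedded successively, each in a thin neighborhood of the preceding one. The main point is that $k$ need not grow during this process. In Section~\ref{s4} we deduce the results stated above, and in Section~\ref{s5} we list some remaining questions.

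\section{Construction of lifts to a $2$-dimensional ANR}\label{s2}

In this section homology is singular, and \emph{acyclic} means having the integral homology of a point. We shall use the standard fact that a separable ANR of dimension at most two is dominated by $2$-dimensional polyhedra, by arbitrarily small homotopies. The polyhedra may be taken compact if the ANR is compact.

\begin{lemma}\label{l1}
Let $P$ be a compact ANR with $\dim P\le 2$, and let $U\subset P$ be an open set which is null-homotopic in $P$. Then $H_2(U;\F_p)=0$ for every prime $p$.
\end{lemma}

\begin{proof}
By the exact sequence of the pair, it suffices to show that $H_3(P,U;\F_p)=0$. The boundary of a relative cycle $z$ lies in a compact set $B\subset U$. Choose a finite $2$-complex $K$ and maps $u:P\to K$, $w:K\to P$ such that $wu$ is homotopic to the identity by a homotopy which keeps $B$ in $U$. After subdivision, $K$ has a subcomplex $K_0$ with $u(B)\subset K_0\subset w^{-1}(U)$. Then the class of $z$ comes from $H_3(K,K_0;\F_p)=0$.
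\end{proof}

For $2$-complexes the next lemma goes back to Adams~\cite{Ad} and Strebel~\cite{St}. We include the proof, since we need it for ANR's.

\begin{lemma}\label{l2}
Let $U$ be a connected separable ANR with $\dim U\le 2$ and $H_2(U;\F_p)=0$ for every prime $p$. Then the covering $\widehat U\to U$ which corresponds to the maximal perfect subgroup of $\pi_1(U)$ is acyclic.
\end{lemma}

\begin{proof}
We begin with an algebraic observation. Let $A$ be a torsion-free abelian group and let $\varphi$ be a homomorphism of projective $\F_p[A]$-modules. If $\F_p\otimes_{\F_p[A]}\varphi$ is injective, then so is $\varphi$. Indeed, after adding the identity of a projective module and enlarging the target, we may assume that both modules are free. The restriction of $\varphi$ to finitely many basis elements is given by a finite matrix. Its image under the augmentation has a nonzero minor of the size of the number of these basis elements. The corresponding minor over the integral domain $\F_p[A]$ is then also nonzero, so the restriction is injective.

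Put $G=\pi_1(U)$. Since $U$ is dominated by a $2$-complex, the chain complex of its universal covering is chain equivalent to a complex $C_2\to C_1\to C_0$ of projective $\Z G$-modules (cf. Wall~\cite{Wall}). Consider the transfinite derived series
\[
G_0=G,\qquad G_{\beta+1}=[G_\beta,G_\beta],\qquad G_\lambda=\bigcap_{\beta<\lambda}G_\beta\quad\text{for limit ordinals }\lambda,
\]
and let $U_\beta$ be the covering corresponding to $G_\beta$. We claim that $H_2(U_\beta;\F_p)=0$ for all $\beta$ and $p$. Equivalently, the maps
\[
\partial_\beta:\F_p[G/G_\beta]\otimes_{\Z G}C_2\to \F_p[G/G_\beta]\otimes_{\Z G}C_1
\]
are injective. For $\beta=0$ this is the hypothesis.

If the claim holds for $\beta$, then $A=G_\beta/G_{\beta+1}=H_1(U_\beta;\Z)$ is torsion-free, by the universal coefficient theorem. Now $\partial_{\beta+1}$ is a homomorphism of projective $\F_p[A]$-modules, and it induces $\partial_\beta$ on coinvariants. Hence it is injective.

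Let $\lambda$ be a limit ordinal, and regard $C_2$ as a summand of a free module. A nonzero element of the domain of $\partial_\lambda$ involves only finitely many cosets of $G_\lambda$. They remain distinct modulo $G_\beta$ for some $\beta<\lambda$. So this element has nonzero image in the domain of $\partial_\beta$, and it cannot be a cycle. This proves the claim.

The series stabilizes at the maximal perfect subgroup. Therefore $H_1(\widehat U;\Z)=0$ and $H_2(\widehat U;\Z)\otimes\F_p=0$. The group $H_2(\widehat U;\Z)$ is a subgroup of a free abelian group, so it vanishes. There is no homology in higher degrees. This completes the proof of Lemma~\ref{l2}.
\end{proof}

Let $d$ be a continuous pseudometric on $P$, with open balls $B(x,r)$. We write $r\prec s$ if $0<r<s$ and $B(x,2r)$ is contained and null-homotopic in $B(x,s)$, for every $x\in P$.

\begin{proposition}\label{p1}
Let $P$ be a compact ANR with $\dim P\le 2$, let $d$ be a continuous pseudometric on $P$, and let $r_0\prec r_1\prec r_2\prec r_3$. Let $K$ be a finite simplicial complex of arbitrary dimension, and let $g:K^{(0)}\to P$ satisfy $d(g(v),g(w))<r_0$ for every edge $vw$. Then $g$ extends to a map $K\to P$ which sends each simplex $\sigma$ into the union of the balls $B(g(v),r_3)$, where $v$ runs over the vertices of $\sigma$.
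\end{proposition}

\begin{proof}
Let $N_i(\sigma)$ be the union of the balls $B(g(v),r_i)$ over the vertices of $\sigma$. These sets increase with $\sigma$. For $i\le 2$ the set $N_i(\sigma)$ lies in $B(g(v),2r_i)$, so it is null-homotopic in $N_{i+1}(\sigma)$. Hence $g$ extends over $K^{(2)}$ so that each edge $\sigma$ goes into $N_1(\sigma)$ and each triangle $\sigma$ goes into $N_2(\sigma)$. Put $U_\sigma=N_2(\sigma)$ and $V_\sigma=N_3(\sigma)$.

\emph{Step 1.} We construct acyclic CW complexes $A_\sigma$, with $A_\tau$ a subcomplex of $A_\sigma$ for $\tau\subset\sigma$ and $A_\sigma\cap A_\tau=A_{\sigma\cap\tau}$, together with compatible maps
\[
a:A_\sigma\to U_\sigma,\qquad q:A_\sigma\to\sigma,
\]
where $q$ is cellular. For $\dim\sigma\le 2$, take $A_\sigma=\sigma$, $a=g$ and $q=\mathrm{id}$.

Let $\dim\sigma\ge 3$, and suppose that the construction is done for the proper faces of $\sigma$. Let $A_{\partial\sigma}$ be the union of the corresponding complexes. By the Mayer--Vietoris sequence, $q:A_{\partial\sigma}\to\partial\sigma$ is a homology equivalence. In particular, $A_{\partial\sigma}$ is connected and its fundamental group is perfect. So $a$ maps it into one component $U$ of $U_\sigma$, and lifts to $\widehat U$. This covering is acyclic by Lemmas~\ref{l1} and~\ref{l2}.

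Factor the lift, up to homotopy, through a cellular map into a CW approximation of $\widehat U$. Let $A_\sigma$ be the mapping cylinder of that cellular map. Then $A_\sigma$ is acyclic and $a$ extends over it. The map $q$ extends because $\sigma$ is contractible.

\emph{Step 2.} We now pass from the complexes $A_\sigma$ to the simplices, by the argument which gives the universal property of Quillen's plus construction. Let $M_\sigma$ and $M_{\partial\sigma}$ be the mapping cylinders of $q$ over $\sigma$ and $\partial\sigma$. We extend $a$ to compatible maps $h:M_\sigma\to V_\sigma$. For $\dim\sigma\le2$, let $h$ be the projection to $\sigma$, followed by $g$.

If $\dim\sigma\ge3$, then by induction $h$ is already defined on
\[
D=A_\sigma\cup_{A_{\partial\sigma}}M_{\partial\sigma}.
\]
The complex $D$ is acyclic, since $H_*(D,A_\sigma)=H_*(M_{\partial\sigma},A_{\partial\sigma})=0$. Since $M_{\partial\sigma}\simeq\partial\sigma$ is simply connected and $A_{\partial\sigma}$ is connected, $\pi_1(A_\sigma)\to\pi_1(D)$ is onto. But $h(A_\sigma)\subset U_\sigma$, which is null-homotopic in $V_\sigma$. Hence $h|_D$ lifts to the universal covering of a component of $V_\sigma$.

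A map from an acyclic complex to a simply connected space is null-homotopic, because all obstruction groups for extending it over the cone vanish. Thus $h|_D$ is null-homotopic in $V_\sigma$, and it extends over $M_\sigma$. The restrictions of $h$ to the simplices $\sigma\subset M_\sigma$ give the required map. This completes the proof of Proposition~\ref{p1}.
\end{proof}

\section{Construction of the cell-like map $\alpha:A\to\mu$}\label{s3}

We recall the Menger compactum $\mu$. Let $M_0=[0,1]^5$. If $M_j$ is a union of grid cubes of side $3^{-j}$, divide each such cube $Q$ into $3^5$ equal cubes, and keep those which meet the $2$-skeleton of $Q$. These are the cubes for which at most two of the five factors are middle thirds. Their union is $M_{j+1}$. The intersection $\mu=\bigcap_j M_j$ contains a copy of every compactum of dimension at most two (cf. Bestvina~\cite{Be}). The aim of this section is the following result.

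\begin{proposition}\label{p2}
For some $k$, there are a compact set $A\subset P_k$ and a cell-like map $\alpha:A\to\mu$.
\end{proposition}

\subsection*{I}
First, we describe a class of embeddings into $P_k$. We use coordinates $(x,s)\in C_k\times J$, and we place everything in the open subset where all $x_e<1$ and $|s|<1$. It is the disjoint union of the following sets:
\begin{itemize}
\item the \emph{axis}, where $x=0$;
\item the \emph{walls} $H_e$, $1\le e\le k$, where only $x_e$ is nonzero;
\item the \emph{chambers} $H_{ef}=H_{fe}$, $e\ne f$, where $x_e$ and $x_f$ are nonzero.
\end{itemize}
The union of $H_e$, $H_f$ and the axis is a plane. Together with $H_{ef}$ it forms a closed $3$-dimensional half-space.

All complexes below are finite regular cell complexes of dimension at most two, and all embeddings are piecewise linear (PL). The $2$-cells will be called \emph{faces}. An embedding of a complex into $P_k$ is \emph{normal} if:
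\begin{enumerate}
\item[(N1)] each vertex lies on the axis, each open edge in a wall, and each open face in a chamber;
\item[(N2)] distinct edges with a common vertex lie in distinct walls, and distinct faces with a common vertex lie in distinct chambers.
\end{enumerate}

Let $T_e=\{x\in C_k: x_e=1,\ x_f\le 1/2\text{ for }f\ne e\}$. This is a star with $k-1$ \emph{legs}, indexed by $f\neq e$.

\begin{lemma}\label{l3}
A normally embedded complex $L$ has arbitrarily thin regular neighborhoods which are unions of blocks $N_\tau$, one for each cell $\tau$, of the following form.
\begin{enumerate}
\item[(a)] For a vertex $v$, the block $N_v$ is a copy of $P_k$, with the same axis, walls and chambers. It meets $L$ in the segments and squares of $C_k\times\{0\}$ which correspond to the edges and faces at $v$.
\item[(b)] For an edge $E$ in $H_e$, we have $N_E=T_e\times J\times E^\circ$, where $E^\circ$ is the closed subarc between the vertex blocks. The leg $f$ corresponds to the chamber $H_{ef}$. The block meets $L$ in $T'\times\{0\}\times E^\circ$, where $T'$ consists of the center and the legs which correspond to the faces at $E$. Each of its ends is the subset $T_e\times J$ of a vertex block.
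\item[(c)] For a face $F$, we have $N_F=F^\circ\times J$, where $F^\circ=F^\circ\times\{0\}$ is the closed subdisk left over by the vertex and edge blocks. It meets these blocks in $\partial F^\circ\times J$.
\end{enumerate}
Adjacent blocks have the same $J$-fibers on their intersection, and their $J$-coordinates agree up to sign.
\end{lemma}

\begin{proof}
The link of $v$ in $P_k$ is the suspension of the complete graph. It consists of two poles, a meridian for each wall, and a lune for each chamber. By (N2), the link of $v$ in $L$ has at most one point on each meridian. In each lune it has at most one arc, and this arc joins the two bounding meridians. Move these points to the equator along the meridians, and straighten the arcs in the lunes. Coning the resulting PL homeomorphism gives (a).

An edge $E$ in $H_e$ has a bicollar in the surface $H_e$. By (N2), in each half-space adjacent to $H_e$ there is at most one face at $E$. Extend the bicollar to a collar in each of these half-spaces, compatible with that face and with the coordinates chosen at the ends of $E$. This gives (b).

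Finally, $F^\circ$ is a properly embedded PL disk in the $3$-manifold obtained from its chamber by removing the interiors of the blocks already chosen. It is two-sided, and the given bicollar of its boundary extends over it. This gives (c). For the collaring and regular neighborhood theorems used here, see Rourke and Sanderson~\cite{RS}.
\end{proof}

A \emph{square complex} is a complex all of whose faces are quadrilaterals. At any stage of a construction in a copy of $P_k$, we call an index $f$ \emph{free} if nothing has yet been placed in the wall $H_f$ or in any chamber $H_{ef}$.

\begin{lemma}\label{l4}
Let $S$ be a square complex with $n_1$ edges and $n_2$ faces. Suppose that a subgraph of $S$ has been embedded in $P_k$, with its vertices on the axis and each edge in a wall of its own. Suppose that only finitely many points of the axis are occupied, and that at least $n_1+6n_2$ indices are free. Then the embedding extends to a normal embedding of a subdivision of $S$ such that:
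\begin{enumerate}
\item[(a)] the new vertices lie at unoccupied points, and every new edge or face lies in a wall or chamber which involves a previously free index;
\item[(b)] no edge of $S$ is subdivided, and each corner of a face of $S$ is divided among at most six faces.
\end{enumerate}
\end{lemma}

\begin{proof}
Put the remaining vertices at unoccupied points of the axis, and draw each remaining edge as an arc in a free wall of its own.

Call a quadrilateral $abcd$ \emph{alternating} if exactly one of $b,d$ lies between $a$ and $c$ on the axis. If $abcd$ is not alternating, divide it into $abcz$ and $azcd$, by a new vertex $z$ and two new edges. Place $z$ so that exactly one of $b,z$ lies between $a$ and $c$, and draw the new edges in two free walls. Both new quadrilaterals are then alternating.

Now let $abcd$ be alternating, and take two free indices $f,f'$. The points $a,b,c,d$ occur in this cyclic order on the one-point compactification of the axis. So we can draw disjoint arcs $ab$, $cd$ in $H_f$ and disjoint arcs $bc$, $da$ in $H_{f'}$. They form a simple closed curve in the plane which bounds $H_{ff'}$. Span it by a disk with interior in this chamber.

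Each side of the quadrilateral lies in a wall $H_e$ of its own. Together with the new arc having the same ends, it forms a simple closed curve in the plane bounding $H_{ef}$ or $H_{ef'}$. Span this curve by a bigon in the chamber. The disk and the four bigons form a subdivision of the quadrilateral.

No chamber is used twice, and two edges in the same wall are disjoint. So we have a normal embedding. Each original face uses at most six free indices, and each of its corners is divided among at most six faces.
\end{proof}

\subsection*{II}
Next, we carry out the inductive step. Let $L_j$ be the $2$-skeleton of the cubical complex $M_j$. Consider the map of the real line which, on each grid interval of length $3^{-j}$, collapses the outer thirds to the ends and stretches the middle third linearly. Apply it in all five coordinates. A cube of $M_{j+1}$ contained in a cube $Q$ of $M_j$ is sent into the $2$-skeleton of $Q$. We obtain a map
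\[
c_j:M_{j+1}\to L_j .
\]
Each cell of $L_{j+1}$ is sent onto a cell of $L_j$ by a coordinate projection, followed by a rescaling. In particular, a square is mapped homeomorphically onto a square, or it is collapsed to an edge or to a vertex.

We call a subdivision $L_j^*$ of $L_j$ \emph{admissible} if, for each square $\sigma$ of $L_j$, every vertex of $L_j^*$ on $\partial\sigma$ belongs to at most twelve faces in $\sigma$. Note that nothing is required of the vertices in the interior of $\sigma$.

Suppose that $L_j^*$ is normally embedded and that blocks have been chosen. For a closed cell $\tau$ of $L_j$, let $O_\tau$ be the union of the blocks of all cells of $L_j^*$ contained in $\tau$. This is a regular neighborhood of $\tau$, so it is contractible. The sets $O_\tau$ increase with $\tau$, and they are disjoint for disjoint cells.

\begin{lemma}\label{l5}
There is a number $k_0$, independent of $j$, such that the following holds for $k\ge k_0$. Suppose that an admissible subdivision of $L_j$ is normally embedded in $P_k$ and that blocks have been chosen. Then some admissible subdivision of $L_{j+1}$ has a normal embedding in $P_k$ which sends each cell $\tau'$ of $L_{j+1}$ into the interior of $O_{c_j(\tau')}$.
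\end{lemma}

\begin{proof}
Write $L=L_j$, $L^*=L_j^*$, $L'=L_{j+1}$ and $c=c_j|_{L'}$. Let $\Gamma$ be the $1$-skeleton of $L$, subdivided as in $L^*$. The word \emph{bounded} will mean bounded by a constant which depends neither on $j$ nor on $k$.

A point of $L$ lies in at most $10$ edges and $40$ squares. By admissibility, the number of cells of $L^*$ at a vertex of $\Gamma$ is therefore bounded. The number of cells of $L'$ mapped into a given cell of $L$ is bounded as well.

\emph{Step 1: over the squares.} Call a square $\sigma'$ of $L'$ \emph{full} if $c$ maps it homeomorphically onto a square $\sigma$. Give the full squares distinct numbers $s(\sigma')\in(0,1/2)$. The $J$-fibers of the blocks over the points of $\sigma$ form an interval bundle over a disk, so we can choose the sign of the $J$-coordinate consistently over $\sigma$. Let $D(\sigma')$ be the parallel copy of $\sigma$ at the level $s(\sigma')$, with the subdivision induced by $L^*$.

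These disks are pairwise disjoint and normally embedded. They use only the walls and chambers which are used by the corresponding cells of $L^*$. Nothing more will be placed in the blocks of cells outside $\Gamma$.

\emph{Step 2: over the edges.} Let $E$ be an edge of $\Gamma$, lying in the wall $H_e$. Over the interior of $E$, the map $c$ is a product projection whose fiber is a graph $G_E$. The vertices of $G_E$ correspond to the edges of $L'$ which pass over $E$. Its edges correspond to the squares of $L'$ which are collapsed onto the edge of $L$ containing $E$.

For each full square $\sigma'$ with $E\subset c(\sigma')$, one side of $\sigma'$ passes over $E$ and so determines a vertex of $G_E$. Join this vertex by a new edge to a new vertex $p(\sigma')$. Denote the resulting graph by $G_E^+$. Its size is bounded.

We embed $G_E^+$ in $T_e\times J$ as follows. All vertices lie on the central line $\{\text{center}\}\times J$. The vertex $p(\sigma')$ lies at the level of $D(\sigma')$. The remaining vertices lie at levels whose absolute values belong to $(1/2,1)$ and are all distinct, also for different $E$.

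Each edge of $G_E^+$ is drawn as an arc in $(\text{leg }f)\times J$, with $0<x_f<1/2$ in its interior, for an index $f$ of its own. We require that $H_f$ contain no edge of $L^*$ at either end of $E$. We also require that $f$ not be used in this step for any other edge of $\Gamma$ meeting $E$. Only boundedly many indices are excluded at each choice. So the choices can be made successively if $k$ is large.

Take the product $G_E^+\times E^\circ\subset N_E$. At an end $v$ of $E$, continue it into $N_v$ by the segments on which $x_e$ decreases from $1$ to $0$ and all other coordinates are constant. Each vertex of $G_E^+$ now traces an edge in $H_e$ with both ends on the axis. For $p(\sigma')$, this is a boundary edge of $D(\sigma')$. Each edge of $G_E^+$ traces a quadrilateral in $H_{ef}$, with two sides in $H_e$ and two sides in $H_f$. We call it a \emph{strip}.

The sides of the strips which lie in the walls $H_f$ within $N_v$, together with the ends of the traced edges, form a graph $A_v$. It is the union of copies of the graphs $G_E^+$, for the edges $E$ of $\Gamma$ at $v$. The only identifications are the following. If $\sigma'$ is full and $E,E'$ are the two edges of $\partial c(\sigma')$ at $v$, then $G_E^+$ and $G_{E'}^+$ share the vertex $p(\sigma')$. Every edge of $A_v$ lies in a wall of its own.

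\emph{Step 3: over the vertices.} Let $v$ be a vertex of $\Gamma$ and put $S_v=c^{-1}(v)$. If $v$ is a vertex of $L$, then $S_v$ is a subcomplex of $L'$. Otherwise it is a graph. For each edge $E$ of $\Gamma$ at $v$, it contains a copy of $G_E$.

Enlarge $S_v$ to an abstract square complex $S_v^+$ in two stages. First, for each such $E$, attach $G_E\times[0,1]$ along $G_E\times\{0\}$. Second, let $\sigma'$ be a full square whose image contains $v$. Let $w$ be the point of $\sigma'$ over $v$, and let $E,E'$ be the edges of $\partial c(\sigma')$ at $v$. Write $w_E$ and $w_{E'}$ for the copies of $w$ in $G_E\times\{1\}$ and $G_{E'}\times\{1\}$. Along the path $w_E,w,w_{E'}$, attach a \emph{corner square} with the vertices
\[
w,\quad w_E,\quad p(\sigma'),\quad w_{E'} .
\]
The graphs $G_E\times\{1\}$ and the new sides of the corner squares form a copy of $A_v$. We identify it with the graph already embedded in $N_v$.

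The size of $S_v^+$ is bounded, and only boundedly many indices are not free in $N_v$. Hence, for large $k$, Lemma~\ref{l4} embeds a subdivision of $S_v^+$ in the interior of $N_v$. It meets the disks and strips exactly in $A_v$. The bounds in Steps 2 and 3 determine $k_0$.

\emph{Step 4: verification.} The union of the disks, the strips, the traced edges and the complexes $S_v^+$ is a subdivision of $L'$. Indeed, the cells of $L'$ appear in it as follows.
\begin{itemize}
\item A cell which is collapsed to a vertex $v$ is a cell of $S_v$.
\item An edge which is mapped onto an edge is a path. It consists of traced edges and of edges $\{w\}\times[0,1]$.
\item A square which is collapsed to an edge is a row of quadrilaterals. These are strips and faces of the cylinders $G_E\times[0,1]$.
\item A full square $\sigma'$ is the disk $D(\sigma')$ with a collar attached. The collar consists alternately of corner squares and of the strips traced by the edges at $p(\sigma')$.
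\end{itemize}
This also shows that each cell $\tau'$ lies in the interior of $O_{c(\tau')}$.

Condition (N1) holds by construction. At a given vertex, the edges and faces of $D(\sigma')$ and the traced edges use distinct walls and chambers, inherited from $L^*$. Each strip uses an additional index of its own. All cells added in Step 3 involve indices which were still free, and they satisfy (N2) among themselves by Lemma~\ref{l4}. Thus (N2) holds.

Finally, consider a vertex on the boundary of a square of $L'$. By the list above, before Lemma~\ref{l4} is applied it lies in at most two quadrilaterals of that square. Here it is important that the disk $D(\sigma')$, whose subdivision may be very complicated, does not meet $\partial\sigma'$. By Lemma~\ref{l4}(b), no new vertices appear on the boundary of the square, and the given vertex lies in at most twelve of its faces. So the subdivision is admissible. This completes the proof of Lemma~\ref{l5}.
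\end{proof}

\subsection*{III}
Finally, we pass to the limit.

\begin{proof}[Proof of Proposition~\ref{p2}]
Fix $k\ge k_0$ so large that Lemma~\ref{l4} applies to $L_0$, with the empty subgraph. It gives a normal embedding of an admissible subdivision of $L_0$. By Lemma~\ref{l5} we obtain embeddings $\iota_j:L_j\to P_k$ for all $j$. At each stage we choose the blocks so thin that
\begin{equation}\label{nest}
O_{\tau'}\subset O_{c_j(\tau')}\quad\text{for every cell $\tau'$ of $L_{j+1}$.}
\end{equation}

For $y\in\mu$, let $M_j(y)$ be the union of the cubes of $M_j$ which contain $y$, and let $L_j(y)$ be its $2$-skeleton. Put
\[
\Phi_j(y)=\bigcup_{\tau\subset L_j(y)}O_\tau .
\]
This is a regular neighborhood of $\iota_j(L_j(y))$. We have $c_j(M_{j+1}(y))\subset L_j(y)$, so $\Phi_{j+1}(y)\subset\Phi_j(y)$ by \eqref{nest}.

This inclusion is null-homotopic. Indeed, $\Phi_{j+1}(y)$ deformation retracts to $\iota_{j+1}(L_{j+1}(y))$. On $L_{j+1}(y)$, the maps $\iota_{j+1}$ and $\iota_jc_j$ both send each cell $\tau'$ into the contractible set $O_{c_j(\tau')}$. Hence they are homotopic in $\Phi_j(y)$, by induction on the cells. The second map extends over $M_{j+1}(y)$, which is star-shaped with center $y$.

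Consequently, $A_y=\bigcap_j\Phi_j(y)$ is a cell-like compactum. If $y\ne y'$, then $L_j(y)$ and $L_j(y')$ are disjoint for large $j$, and so $A_y\cap A_{y'}=\emptyset$.

For each $j$, the set $\{(y,z): y\in\mu,\ z\in\Phi_j(y)\}$ is a finite union of sets $(Q\cap\mu)\times O_\tau$, where $Q$ is a cube of $M_j$. Hence it is compact, and so is
\[
\{(y,z)\in\mu\times P_k: z\in A_y\}.
\]
The projection of this set to $P_k$ is injective, so it is a homeomorphism onto $A=\bigcup_y A_y$. The other projection now gives a continuous map $\alpha:A\to\mu$ with $\alpha^{-1}(y)=A_y$. This completes the proof of Proposition~\ref{p2}.
\end{proof}

\section{Proofs of Theorems~\ref{A} and~\ref{B}}\label{s4}

We shall use the standard fact that a compactum $Y$ has dimension at most two if, for every $\varepsilon>0$, it admits a map to a compactum of dimension at most two whose point inverses have diameter less than $\varepsilon$.

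\begin{proof}[Proof of Theorem~\ref{A}]
Give $P$ the pseudometric $d(x,x')=d_Y(f(x),f(x'))$. Since $f$ is cell-like and $P$ is an ANR, each neighborhood $V$ of a point of $Y$ contains a neighborhood $U$ of this point such that $f^{-1}(U)$ is null-homotopic in $f^{-1}(V)$ (cf. Lacher~\cite{La}). By compactness, for every $s>0$ there is $r\prec s$. Given $\varepsilon>0$, choose $r_0\prec r_1\prec r_2\prec r_3<\varepsilon/4$.

Cover $Y$ by finitely many open balls of radius $r_0/2$, with centers $y_v$. Let $K$ be the nerve and let $\kappa:Y\to K$ be a canonical map. Choose $g(v)\in f^{-1}(y_v)$, and extend $g$ over $K$ by Proposition~\ref{p1}. Then
\[
d_Y(fg\kappa(y),y)<r_3+r_0/2\quad\text{for all }y\in Y .
\]
Thus the point inverses of $g\kappa:Y\to P$ have diameter less than $\varepsilon$. It follows that $\dim Y\le2$. A finite-dimensional cell-like image of a compact ANR is an ANR (cf. Lacher~\cite{La}). This completes the proof of Theorem~\ref{A}.
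\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Let $k$ and $\alpha:A\to\mu$ be as in Proposition~\ref{p2}.

(a) By Theorem~\ref{known}(a), there is a cell-like map $\beta:Z\to Y$ with $\dim Z\le 2$. We may assume that $Z\subset\mu$. For each $y\in Y$, the restriction
\[
\alpha:\alpha^{-1}(\beta^{-1}(y))\to\beta^{-1}(y)
\]
is a cell-like map between finite-dimensional compacta. Such a map is a shape equivalence (Sher~\cite{Sh}). Hence its domain is cell-like, and $\beta\alpha:\alpha^{-1}(Z)\to Y$ is a cell-like map.

(b) Let $Y$ be the compactum of Theorem~\ref{known}(b). Since $\dim Y>3$, some map $u:Y_0\to S^3$ of a closed subset does not extend over $Y$. By the homotopy extension theorem, $u$ is essential, and so $\dim Y_0\ge3$. On the other hand, $\dim_{\Z}Y_0\le 2$. The two dimensions agree for finite-dimensional compacta by Alexandroff's theorem, so $\dim Y_0=\infty$.

By (a), there is a cell-like map $A_0\to Y_0$ with $A_0\subset P_k$ compact. The quotient map
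\[
P_k\to X=P_k\cup_{A_0}Y_0
\]
is cell-like, and $X$ is infinite-dimensional because it contains $Y_0$. Since $X\setminus Y_0\cong P_k\setminus A_0$ has dimension at most three, $u$ extends to a map $X\to S^3$. The extension is essential, because $u$ is. This completes the proof of Theorem~\ref{B}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C}]
Let $P\subset M^n$ be a compact ANR of dimension at most two which contains the nondegenerate point inverses. Then $f|_P:P\to f(P)$ is cell-like, so $\dim f(P)\le 2$ by Theorem~\ref{A}. The complement of $f(P)$ is homeomorphic to $M^n\setminus P$. By the countable sum theorem $X$ is finite-dimensional, and therefore it is a generalized $n$-manifold.

For the second assertion, note that every finite graph embeds in $S^3$. Hence $C_k$ embeds in $\R^4$, and $P_k$ embeds in every manifold $M^n$ with $n\ge5$. The map $M^n\to M^n\cup_{A_0}Y_0$ is cell-like, its nondegenerate point inverses lie in $P_k$, and its image is infinite-dimensional.
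\end{proof}

\begin{proof}[Proof of Corollary~\ref{D}]
The compacta in the sequence are finite-dimensional and locally contractible, so they are ANR's. Given $\varepsilon>0$, the common contractibility function provides numbers $r_0\prec r_1\prec r_2\prec r_3<\varepsilon/4$ which work for all of them. Choose a member $P$ of the sequence which lies at Hausdorff distance less than $r_0/4$ from $Y$, in a common metric space.

Cover $Y$ by finitely many open balls of radius $r_0/4$, with centers $y_v$, nerve $K$ and canonical map $\kappa$. Choose $g(v)\in P$ at distance less than $r_0/4$ from $y_v$, and apply Proposition~\ref{p1}. The map $g\kappa:Y\to P$ moves every point by less than $r_3+r_0/2$. So its point inverses have diameter less than $\varepsilon$.
\end{proof}

\section{Epilogue}\label{s5}

We close with three questions suggested by the proofs.

By the theorem of Kozlowski and Walsh~\cite{KW} and Theorem~\ref{B}, the behavior of cell-like maps on a $3$-dimensional polyhedron depends on its singularities. The construction in Section~\ref{s3} uses both kinds of singular points of $P_k$. The walls carry the edges of each new complex, and the axis carries its vertices. Can the axis be dispensed with? In other words, can a cell-like map raise the dimension of $T\times[0,1]^2$, where $T$ is a finite tree?

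We have made no attempt to optimize $k$. Polyhedra of this general form also occur in knot theory: Kearton and Kurlin~\cite{KK} found one $3$-dimensional polyhedron into which every surface link in $\R^4$ can be isotoped. What is the least $k$ for which Theorem~\ref{B}(a) holds?

Finally, Theorem~\ref{B}(a) says that in cohomological dimension two, the domains of cell-like resolutions can all be placed in one polyhedron of the next dimension. By Theorem~\ref{A}, applied to the maps $P\to P\cup_AY$, no compact ANR of smaller dimension will do. Is there, for each $n\ge 3$, a compact $(n+1)$-dimensional polyhedron whose compact subsets admit cell-like maps onto all compacta $Y$ with $\dim_{\Z}Y\le n$?

\end{document}
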